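\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\caS}{\mathcal S}
\newcommand{\caT}{\mathcal T}
\newcommand{\caC}{\mathcal C}
\DeclareMathOperator{\spr}{sp}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{corollary}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}
\newtheorem{example}[prop]{Example}
\newtheorem*{question}{Question}

\begin{document}
\title[The cone of Schur nonnegative immanants]{Universality and undecidability results on the cone of Schur nonnegative immanants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An immanant is Schur nonnegative if its value on every Jacobi--Trudi matrix is a nonnegative combination of Schur functions. Using the solutions of Horn's problem and of Hilbert's tenth problem, we determine which cones occur as rational linear sections of the cones of Schur nonnegative immanants. They are exactly the pointed cones cut out by recursively enumerable sets of rational linear inequalities.

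It follows that the problem of effectively characterizing Schur nonnegative immanants has a negative solution. For each sufficiently large fixed $n$, no algorithm decides whether an $n\times n$ immanant is Schur nonnegative, and the cone of such immanants is neither finitely generated nor semialgebraic.
\end{abstract}

\maketitle

\section{Introduction}

Let $x=(x_{ij})$ be an $n\times n$ matrix of indeterminates, and for $w\in S_n$ let $x_w=x_{1,w(1)}\cdots x_{n,w(n)}$. An \emph{immanant} is a real linear combination of the $x_w$. A \emph{Jacobi--Trudi matrix} is a square submatrix of the infinite matrix $(h_{j-i})$ of complete homogeneous symmetric functions. An immanant is \emph{Schur nonnegative} if its value on every $n\times n$ Jacobi--Trudi matrix is a nonnegative combination of Schur functions. The first example is the determinant, whose values are the skew Schur functions. The Schur nonnegative immanants form a closed convex cone $\caS_n$.

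Many elements of $\caS_n$ have been identified. The following results are the closest to ours:
\begin{itemize}
\item Haiman \cite{Haiman} proved Stembridge's conjecture \cite{Stembridge} that the immanants of irreducible characters lie in $\caS_n$. This strengthened a theorem of Greene \cite{Greene} which had been conjectured by Goulden and Jackson \cite{GJ}.
\item Drake, Gerrish and Skandera \cite{DGS1,DGS2} showed that $x_u-x_w\in\caS_n$ if and only if $u\le w$ in Bruhat order.
\item Building on Haiman's argument, Rhoades and Skandera \cite{RS} showed that $\caS_n$ contains the simplicial cone spanned by the Kazhdan--Lusztig immanants.
\end{itemize}
Each element of $\caS_n$ gives an infinite family of inequalities, so such results have many consequences. The last one, for instance, underlies the Schur positivity theorems of Lam, Postnikov and Pylyavskyy \cite{LPP} and of Chan, Chen, Pak and Soskin \cite{CCPS}.

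This work leaves open the problem of characterizing all Schur nonnegative immanants. As far as we are aware, it was not known whether $\caS_n$ is always finitely generated, or whether there is any finite procedure for testing membership in it. For the immanants that are nonnegative on all totally nonnegative matrices, which are usually studied alongside $\caS_n$, such a procedure does exist, since that cone is semialgebraic over $\Q$ by the Tarski--Seidenberg theorem.

Some positivity problems of a different kind are known to be undecidable:
\begin{itemize}
\item Hatami and Norine \cite{HN} proved this for linear inequalities among graph homomorphism densities.
\item Acevedo, Blekherman, Debus and Riener \cite{ABDR} and Debus and Schabert \cite{DS} proved it for pointwise nonnegativity of symmetric functions, in several sets of variables and in one set respectively.
\end{itemize}

Here we show that there is no effective characterization of $\caS_n$ for large $n$. Our main result, Theorem \ref{thm:main}, says that a cone is a rational linear section of some $\caS_n$ if and only if it is pointed and is defined by a recursively enumerable set of rational linear inequalities. We deduce in Corollary \ref{cor:main} that, for every sufficiently large \emph{fixed} $n$, membership in $\caS_n$ is undecidable and $\caS_n$ is not semialgebraic. Even the best constant in a Schur nonnegative inequality between two integral immanants can be a noncomputable number.

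From \cite{HN} we borrow the idea of representing an integer variable by a discrete set of extreme points on a curve, with a penalty for leaving that set. Most of the work lies in finding such points. An immanant uses each row and column only once, and it must be tested on \emph{all} Jacobi--Trudi matrices, so every relation that we need among the row and column indices has to be enforced by the immanant itself. Moreover, comparisons between monomials are unchanged when the indices are rescaled, so they cannot detect that the indices are integers. To detect this, we compare a monomial with the determinant, using the Horn inequalities.

The values of $n$ produced by the proof are very large, and we do not estimate them. Our immanants are not given by class functions, so the results have no bearing on the conjectures of \cite{Stembridge,Haiman} about monomial immanants.

\section{Preliminaries}

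\subsection{Notation and conventions}
A \textbf{shape} of size $n$ is a pair $(a,b)$ of integer sequences $a_1<\dots<a_n$ and $b_1<\dots<b_n$. Its Jacobi--Trudi matrix is $(h_{b_j-a_i})$, where $h_0=1$ and $h_k=0$ for $k<0$. We call $a_i$ and $b_j$ the \textbf{positions} of row $i$ and column $j$, and $b_j-a_i$ the \textbf{entry} of $x_{ij}$. Differences of consecutive positions are \textbf{gaps}. Put $\mu(w)=(b_{w(i)}-a_i)_{i=1}^n$.

For a dominant (weakly decreasing) $\lambda\in\Z^n$, let $V_\lambda$ be the irreducible representation of $GL(n,\mathbb C)$ with highest weight $\lambda$. Let $K_{\lambda,\mu}$ be the multiplicity of the weight $\mu\in\Z^n$ in $V_\lambda$, and let $c(\lambda;\kappa,\kappa')$ be the multiplicity of $V_{\kappa'}$ in $V_\lambda\otimes V_\kappa$.

\begin{definition}
A \textbf{coefficient} at the shape $(a,b)$ is a linear functional on immanants of the form
\[ \phi_\lambda\Big(\sum_w f_wx_w\Big)=\sum_w f_wK_{\lambda,\mu(w)}. \]
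We write $f\preceq g$ at this shape if $\phi_\lambda(f)\le\phi_\lambda(g)$ for all dominant $\lambda\in\Z^n$.
\end{definition}

If $\lambda$ is a partition with at most $n$ parts, then $\phi_\lambda(f)$ is the coefficient of $s_\lambda$ in $f(h_{b_j-a_i})$, and no other Schur functions occur. Adding the same integer to all parts of $b$ and of $\lambda$ does not change $\phi_\lambda$. Hence $f\in\caS_n$ if and only if $f\succeq0$ at every shape, and the set of coefficients at a shape depends only on its gaps.

For $\mu\in\R^n$, let $|\mu|=\sum\mu_i$, let $\bar\mu$ be obtained by subtracting $|\mu|/n$ from each coordinate, and let $\spr(\mu)=\max\mu_i-\min\mu_i$. Let $S_j(\mu)$ be the sum of the $j$ largest coordinates of $\bar\mu$, and put $j^*=\min(j,n-j)$. If $|\mu|=|\nu|$, we write $\mu\trianglerighteq\nu$ when $S_j(\mu)\ge S_j(\nu)$ for all $j$. With $y_+=\max(y,0)$, this is equivalent to
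\begin{equation}\label{eq:major}
\sum_i(\mu_i-u)_+\ge\sum_i(\nu_i-u)_+\quad\text{for all }u\in\R.
\end{equation}
Finally, $\rho=(n-1,\dots,1,0)$. We use the following standard facts.
\begin{enumerate}[(F1)]
\item We have $K_{\lambda,\mu}>0$ if and only if $|\lambda|=|\mu|$ and $\lambda\trianglerighteq\mu$. If $\mu\trianglerighteq\nu$, then $K_{\lambda,\mu}\le K_{\lambda,\nu}$. In particular, $0\preceq x_w\preceq x_{\mathrm{id}}$ at every shape.
\item (Brauer--Klimyk) If $a^+$ and $b^+$ denote $a$ and $b$ in decreasing order, then $\phi_\lambda(\det)=c(\lambda;a^+-\rho,b^+-\rho)$.
\item If $K_{\lambda',\mu'}>0$, then $K_{\lambda+\lambda',\mu+\mu'}\ge K_{\lambda,\mu}$. Likewise, adding a triple with $c>0$ to another triple does not decrease $c$. Both statements follow from the Borel--Weil theorem, because multiplication by a nonzero section is injective.
\end{enumerate}

\subsection{Products of immanants}
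Suppose that the rows and the columns of $x$ are divided among square \textbf{blocks}, whose rows and columns need not be consecutive. A shape restricts to a shape of each block. If $f_i$ is an immanant of the $i$th block, then $\prod f_i$ is an immanant of $x$.

\begin{lemma}\label{lem:product}
Fix a shape.
\begin{enumerate}
\item For each coefficient $\phi$, the multilinear form $\phi(\prod f_i)$ is a nonnegative combination of forms $\prod\phi_i(f_i)$, where $\phi_i$ is a coefficient of the $i$th block.
\item Let $\phi_{\lambda^i}$ be a nonzero coefficient of the $i$th block. If the $\lambda^i$ can be concatenated in some order to give a dominant weight $\lambda$, then $\phi_\lambda(\prod f_i)=\prod\phi_{\lambda^i}(f_i)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), restrict $V_\lambda$ to the Levi subgroup determined by the blocks. For (2), order the blocks as in the concatenation. Since $\phi_{\lambda^i}\ne0$, the entries of each monomial of the $i$th block have sum $|\lambda^i|$. So all the relevant weights differ from $\lambda$ by elements of the root lattice of the Levi subgroup. The sum of these weight spaces of $V_\lambda$ is the irreducible representation $\bigotimes V_{\lambda^i}$ of that subgroup.
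\end{proof}

\subsection{Two estimates for multiplicities}
Let $\varpi_i\in\Z^n$ consist of $i$ parts equal to $n-i$ followed by $n-i$ parts equal to $-i$. Given an integer $q>n$ and a dominant $\lambda$, put $l_i=\lambda_i-\lambda_{i+1}$ and
\begin{equation}\label{eq:split}
\lambda'=\sum_{i=1}^{n-1}\lfloor l_i/q\rfloor\,\varpi_i,\qquad\lambda''=\lambda-\lambda'.
\end{equation}
Then $|\lambda'|=0$, and $\lambda''-\theta\lambda$ is weakly decreasing for $\theta=1-n/q$. Hence $\lambda''$ is dominant and
\begin{equation}\label{eq:theta}
\spr(\lambda')\le\tfrac nq\spr(\lambda),\qquad\spr(\lambda'')\ge\theta\spr(\lambda),\qquad S_j(\lambda'')\ge\theta S_j(\lambda).
\end{equation}

\begin{lemma}\label{lem:double}
For all $\mu$, we have $K_{\lambda,\mu}\le(2q)^{\binom n2}K_{\lambda',0}$.
\end{lemma}
\begin{proof}
Let $N$ be the number of distinct weights of $V_\lambda$. By (F3), $K_{2\lambda,\mu+\nu}\ge K_{\lambda,\mu}$ for each such weight $\nu$, so $NK_{\lambda,\mu}\le\dim V_{2\lambda}$. Also by (F3), $V_{\lambda'}$ has at most $N$ distinct weights, so $\dim V_{\lambda'}\le NK_{\lambda',0}$ by (F1). Since $2l_i+1\le2q(\lambda'_i-\lambda'_{i+1}+1)$, the Weyl dimension formula gives $\dim V_{2\lambda}\le(2q)^{\binom n2}\dim V_{\lambda'}$.
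\end{proof}

The second estimate uses the solution of Horn's problem, of which we need only the following part. See \cite{Fulton} for an exposition.

\begin{theorem}[\cite{Klyachko,KT}]\label{thm:horn}
Let $\kappa,\lambda,\kappa'\in\Z^n$ be dominant with $|\kappa|+|\lambda|=|\kappa'|$. Then $c(\lambda;\kappa,\kappa')>0$ provided that
\[ \sum_{i\in I'}\kappa'_i\le\sum_{i\in I}\kappa_i+\sum_{j\in J}\lambda_j \]
for all $0<r<n$ and all $r$-element subsets $I,J,I'$ of $\{1,\dots,n\}$ with $\sum_Ii+\sum_Jj=\sum_{I'}i+\binom{r+1}2$.
\end{theorem}

\begin{lemma}\label{lem:horn}
Let $\kappa,\lambda,\kappa'$ be dominant with $|\kappa|+|\lambda|=|\kappa'|$, and let $s>0$ and $0<\delta<1$. Suppose that $\bar\kappa$ and $\bar\kappa'$ differ from $s\bar\rho$ by at most $e$ in each coordinate, and that
\[ \spr(\lambda)\le(1-\delta)ns,\qquad\delta\|\bar\lambda\|_1\ge8ne. \]
Then $c(\lambda;\kappa,\kappa')>0$.
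\end{lemma}
\begin{proof}
The inequalities of Theorem \ref{thm:horn} may be checked on $\bar\kappa,\bar\lambda,\bar\kappa'$. Given $I,J,I'$, let $\iota$ be the number of pairs $j>j'$ with $j\in J$ and $j'\notin J$. Then $\iota=\sum_{I'}i-\sum_Ii$. The vectors $\bar\kappa-s\bar\rho$ and $\bar\kappa'-s\bar\rho$ have sum zero, so
\[ \sum_I\bar\kappa_i-\sum_{I'}\bar\kappa'_i\ge s\iota-2er^*. \]
Put $D=\sum|\lambda_j-\lambda_{j'}|$, summed over all $j\in J$ and $j'\notin J$. Summing over the same pairs,
\[ n\Big(s\iota+\sum_J\bar\lambda_j\Big)=\sum_{j<j'}|\lambda_j-\lambda_{j'}|+\sum_{j>j'}\big(ns-|\lambda_j-\lambda_{j'}|\big)\ge\delta D. \]
It is therefore enough to show that $D\ge r^*\|\bar\lambda\|_1/4$. Let $m$ and $m'$ be the means of $\lambda$ on $J$ and on its complement. Then
\[ \sum_{j\in J}|\lambda_j-m'|\le\frac D{n-r},\qquad\sum_{j\notin J}|\lambda_j-m|\le\frac Dr,\qquad|m-m'|\le\frac D{r(n-r)}. \]
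The mean of $\lambda$ lies between $m$ and $m'$, so $\|\bar\lambda\|_1\le\frac{2nD}{r(n-r)}\le4D/r^*$.
\end{proof}

\section{Combinatorial Criteria for Comparing Immanants}

This section gives three kinds of inequalities $f\preceq g$ whose validity depends on the shape. The first detects linear inequalities among the gaps, the second measures a ratio of gaps, and the third detects whether the gaps are bounded.

\subsection{Pairs of monomials}

\begin{definition}
A \textbf{test} is a pair $(A,B)$ of coprime monomials in the $x_{ij}$ which have the same degree in each row and in each column. Given a shape, put
\[ \Psi(u)=\sum_{x_{ij}\text{ in }A}(b_j-a_i-u)_+-\sum_{x_{ij}\text{ in }B}(b_j-a_i-u)_+, \]
counting factors with multiplicity. The shape \textbf{passes} the test if $\Psi(u)<0$ for some $u\in\R$.
\end{definition}

The function $\Psi$ is piecewise linear and vanishes for large $|u|$. So if the shape passes, we can take $u$ to be the entry of a factor of $A$ or $B$. If $A$ and $B$ are monomials $x_w$ of a block and the shape fails, then $A\preceq B$ by \eqref{eq:major} and (F1).

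\subsubsection{Tests for linear inequalities}
A \textbf{point} consists of one row and one column. A \textbf{ruler} is a sequence of points, numbered $0,\dots,s$, whose rows and columns both increase. Write $a_j,b_j$ for the positions of its $j$th point. Its $j$th \textbf{cell} lies between points $j-1$ and $j$, and we put
\[ g_j=a_j-a_{j-1},\qquad g'_j=b_j-b_{j-1},\qquad m_j=\min(g_j,g'_j). \]
Let $v\in\Z^s$ be nonzero and let $R\ge\|v\|_1$ be an integer. Put $c_{jj}=v_j$, and $c_{ij}=R$ for $i\ne j$. Define the test $\caT(v,R)=(A,B)$ by writing in lowest terms
\[ \frac AB=\prod_{i,j=1}^s\left(\frac{x_{i-1,j}\,x_{i,j-1}}{x_{i-1,j-1}\,x_{ij}}\right)^{c_{ij}}. \]
The product with all exponents equal to $R$ telescopes. Hence $A$ and $B$ involve only $x_{0s}$, $x_{s0}$, and the $x_{ij}$ with $|i-j|\le1$.

Let $\ell_{ij}(u)$ be the length of $[a_{i-1},a_i]\cap[b_{j-1}-u,b_j-u]$, and let $o(u)=\sum_{i\ne j}\ell_{ij}(u)$. The fraction indexed by $(i,j)$ contributes $\ell_{ij}(u)$ to $\Psi(u)$, so
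\begin{equation}\label{eq:psi}
\Psi(u)=\sum_jv_j\ell_{jj}(u)+R\,o(u).
\end{equation}
In particular, if $a=b$ on the ruler, then $\Psi(0)=\sum v_jm_j$. Let $e_1,\dots,e_s$ be the standard basis of $\Z^s$.

\begin{lemma}\label{lem:ruler}
The following hold for every shape.
\begin{enumerate}
\item If $\ell_{ii}(u)>0$, then $\ell_{jj}(u)\ge m_j-o(u)$ for all $j\ne i$.
\item If the shape passes $\caT(v,R)$, then $\sum v_jm_j<0$.
\item If it passes $\caT(-e_i,R)$ for all $i$, then $|g_j-g'_j|<\frac2R\min_im_i$ for $1<j<s$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), suppose $j>i$; the other case is symmetric. If $a_s\le b_s-u$, then $[a_{j-1},a_j]\subseteq[b_0-u,b_s-u]$, so $g_j\le\ell_{jj}(u)+o(u)$. Otherwise $[b_{j-1}-u,b_j-u]\subseteq[a_0,a_s]$, and the same bound holds for $g'_j$.

For (2), let $\Psi(u)<0$. Then some $i$ has $v_i<0$ and $\ell_{ii}(u)>0$. Using (1) when $v_j>0$ and $\ell_{jj}(u)\le m_j$ when $v_j<0$, we get $\sum v_jm_j\le\Psi(u)<0$.

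For (3), choose $i$ with $m_i$ minimal, and choose $u$ with $R\,o(u)<\ell_{ii}(u)\le m_i$. By (1), every $\ell_{jj}(u)$ is positive. So for $0<j<s$, the interval between $a_j$ and $b_j-u$ is counted by $\ell_{j+1,j}(u)$ or by $\ell_{j,j+1}(u)$. Thus $|b_j-a_j-u|\le o(u)<m_i/R$, which gives the claim.
\end{proof}

\subsubsection{Splitting tests}\label{sec:split}
The tests above use rows and columns repeatedly, so their monomials are not immanants. Given finitely many tests on a matrix, we now enlarge the matrix so that each test has a block of its own. The original rows and columns are called the \textbf{core}.

For each test $(A,B)$ and each core row, pair the factors of $A$ in that row with the factors of $B$ in that row, and create one \textbf{auxiliary} row for each pair. The two factors in a pair lie in different core columns, since $A$ and $B$ are coprime. Place the auxiliary row before the core row if the factor of $A$ lies in the later column, and after it otherwise. A core row and its auxiliary rows form a \textbf{cluster} of consecutive rows. Do the same with the roles of rows and columns exchanged. Now move every factor to its auxiliary row and column. Each test becomes a \textbf{split test}, consisting of two monomials $x_w$ of one block.

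A shape of the enlarged matrix is \textbf{tight} if the positions in each cluster are consecutive integers. Any shape can be tightened by moving the auxiliary positions toward the core, which stays fixed.

\begin{lemma}\label{lem:split}
Let $\Psi$ and $\Psi_{\mathrm{tight}}$ be the functions of a split test at a shape and at its tightening. Let $\Psi_{\mathrm{core}}$ be the function of the original test at the core positions. Then
\[ \Psi_{\mathrm{core}}\le\Psi_{\mathrm{tight}}\le\Psi. \]
Moreover, $\Psi_{\mathrm{tight}}-\Psi_{\mathrm{core}}$ is at most the sum of the distances, in a tight shape, from the auxiliary rows and columns of the test to their cores.
\end{lemma}
\begin{proof}
An auxiliary row in position $a$ contributes $(b-a-u)_+-(b'-a-u)_+$, where $b$ and $b'$ are the column positions of its factors of $A$ and $B$. This is weakly decreasing in $a$ if $b\ge b'$ and weakly increasing if $b\le b'$, and its slope has absolute value at most $1$. By our placement rule, moving the row toward its core cannot increase $\Psi$. The same argument applies to columns. Neither kind of move changes the order of positions in different clusters.
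\end{proof}

We call the sum of distances in Lemma \ref{lem:split} the \textbf{loss} of the test.

\subsection{An inequality for $3\times3$ immanants}
For a shape of size $3$ with row gaps $g_1,g_2$ and column gaps $g'_1,g'_2$, put
\begin{gather*}
r=\min(g_1,g'_1),\qquad d=\min(g'_2-g_1,\;g_2-g'_1),\\
E=x_{213}-x_{132},\qquad H=x_{132}-x_{231}-x_{312}+x_{321}.
\end{gather*}

\begin{prop}\label{prop:three}
If $d>0$, then $E\succeq0$ and $0\preceq dH\preceq rE$ at this shape. Moreover, some coefficient has $\phi(H)=r$ and $\phi(E)=d$.
\end{prop}
\begin{proof}
Write $y_{ij}=b_j-a_i$, and let $|\lambda|=|b|-|a|$. Put $\gamma=1+\min(\lambda_1-\lambda_2,\lambda_2-\lambda_3)$. By the usual description of the weights of $GL(3,\mathbb C)$, the number $K_{\lambda,\mu}$ is the length of
\[ [0,\gamma]\cap(-\infty,\,\lambda_1+1-\max\mu]\cap(-\infty,\,\min\mu+1-\lambda_3] \]
whenever $|\mu|=|\lambda|$. For $w=132,231,312,321$, the largest and smallest coordinates of $\mu(w)$ are, respectively,
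\[ (y_{23},y_{32}),\quad(y_{23},y_{32}-g'_1),\quad(y_{23}+g_1,y_{32}),\quad(y_{23}+g_1,y_{32}-g'_1). \]
Put $p=\lambda_1+1-y_{23}$ and $q=y_{32}+1-\lambda_3$. Then $\phi_\lambda(H)$ is the length of
\[ [0,\gamma]\cap[p-g_1,p]\cap[q-g'_1,q], \]
so $0\le\phi_\lambda(H)\le r$. The coordinates of $\mu(213)$ lie in $[y_{32}+d,y_{23}-d]$, and one of them is an endpoint of this interval. In particular, $\phi_\lambda(E)\ge0$.

Since $\lambda_2=y_{11}-p+q$, we have
\begin{align*}
1+\lambda_1-\lambda_2&=p+(g'_2-g_1)+(p-q+g'_1),\\
1+\lambda_2-\lambda_3&=q+(g_2-g'_1)+(q-p+g_1).
\end{align*}
If $\phi_\lambda(H)>0$, then $p$, $q$ and the last summand in each line are positive. Hence $\gamma>\min(p,q)+d$, which gives $\phi_\lambda(E)\ge d$. This proves $dH\preceq rE$. Taking $p=q=r$ gives a dominant $\lambda$ with $\phi_\lambda(H)=r$ and $\phi_\lambda(E)=d$.
\end{proof}

\begin{example}
Let $a=b=(0,1,4)$, so that $r=1$ and $d=2$, and let $\lambda=(3,0,-3)$. The weights $\mu(213)=(1,-1,0)$ and $\mu(132)=(0,3,-3)$ have multiplicities $3$ and $1$, and the other three monomials of $H$ contribute $0$. Thus $\phi_\lambda(H)=1$ and $\phi_\lambda(E)=2$.
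\end{example}

\subsection{A monomial and the determinant}\label{sec:det}
If all gaps equal $t$, the weights $\mu(w)$ scale with $t$, whereas by (F2) the determinant is governed by $(t-1)\rho$. We use this discrepancy to distinguish small gaps from large ones.

Fix an integer $L\ge2$ and an even integer $k\ge2$, and put
\[ n=100Lk,\qquad\varepsilon=\frac1{400L},\qquad t_0=2^{n+3}. \]
For real $t>0$, call a shape of size $n$ \textbf{$t$-regular} if all its gaps are at least $2^{-n-2}t$ and, for all $i$,
\[ |a_i-a_1-(i-1)t|\le\varepsilon kt,\qquad|b_i-b_1-(i-1)t|\le\varepsilon kt. \]
Define $\sigma,\tau,\tau'\in S_n$ by their displacement vectors $(w(i)-i)_i$, in which exponents denote repetition:
\begin{align*}
\sigma&:\ \big((n-11k)^k,\ (-k)^{n-11k},\ 0,\dots,0\big),\\
\tau&:\ \big(n-10k,\ (-1)^{n-10k},\ 0,\dots,0\big),\\
\tau'&:\ \big(1^{3k/2},\ -3k/2,\ 0,\dots,0\big).
\end{align*}
Put $\Theta=\det+x_\tau+x_{\tau'}$. Call a shape \textbf{exceptional} if it has a coefficient with $\phi(x_\sigma)>0$ and $\phi(\Theta)=0$.

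\begin{prop}\label{prop:det}
There is a positive integer $C_0$ with the following properties.
\begin{enumerate}
\item At a $t$-regular shape, either $x_\sigma\preceq C_0\Theta$, or else $t<t_0$ and the shape is exceptional.
\item Every $t$-regular shape with $t\le2L$ is exceptional.
\end{enumerate}
\end{prop}
\begin{proof}
Write $S_j(w)$ for $S_j$ of the displacement vector of $w$. At a $t$-regular shape, the $i$th coordinate of $\overline{\mu(w)}$ is $(w(i)-i)t$ plus an error of absolute value at most $4\varepsilon kt\le kt/100$. These errors have sum zero, so
\[ |S_j(\mu(w))-tS_j(w)|\le ktj^*/100. \]
For $0<j<n$, we have
\begin{gather*}
S_j(\sigma)=\min\big(j(n-11k),\,k(n-11k),\,k(n-j)\big)\ge kj^*,\\
S_j(\tau)=\min(n-10k,\,n-j),\qquad S_j(\tau')=\min(j,\,3k/2).
\end{gather*}
Thus $S_j(\tau)\le\frac34S_j(\sigma)$ for $j\ge2$, and $S_j(\tau')\le\frac34S_j(\sigma)$ for $j\le n-2$. In these respective ranges, $S_j(\mu(\tau))$ and $S_j(\mu(\tau'))$ are at most $0.76\,tS_j(\sigma)$.

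To prove (1), let $\phi_\lambda(x_\sigma)>0$, so that $\lambda\trianglerighteq\mu(\sigma)$. Write $\lambda=\lambda'+\lambda''$ as in \eqref{eq:split}, with $q=2^{n+4}n^2$. By \eqref{eq:theta},
\[ S_j(\lambda'')\ge0.9\,tS_j(\sigma),\qquad\|\bar\lambda''\|_1\ge2S_k(\lambda'')\ge knt. \]
We distinguish three cases.

\emph{Case 1: $\bar\lambda''_1\ge(n-9k)t$.} Then $S_1(\lambda'')\ge S_1(\mu(\tau))$, so $\lambda''\trianglerighteq\mu(\tau)$. By (F1) and (F3), $\phi_\lambda(x_\tau)\ge K_{\lambda',0}$.

\emph{Case 2: $\bar\lambda''_n\le-2kt$.} Then $S_{n-1}(\lambda'')\ge S_{n-1}(\mu(\tau'))$, and in the same way $\phi_\lambda(x_{\tau'})\ge K_{\lambda',0}$.

\emph{Case 3: neither holds.} Then $\spr(\lambda'')<(n-7k)t$. By \eqref{eq:theta}, $\spr(\lambda)\le2nt$, and $m=\spr(\lambda')$ is at most $2^{-n-3}t$. Suppose that $t\ge t_0$. Then $m+1\le2^{-n-2}t$, so
\[ \kappa=a^+-(m+1)\rho,\qquad\kappa'=b^+-(m+1)\rho \]
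are dominant. Apply Lemma \ref{lem:horn} to $\kappa,\lambda'',\kappa'$ with $s=t-m-1$, $\delta=6k/n$ and $e=2\varepsilon kt$. Its hypotheses hold because $(1-\delta)ns\ge(1-\delta)(n-k)t\ge(n-7k)t$ and $\delta\ge16\varepsilon$. So $c(\lambda'';\kappa,\kappa')>0$, and (F2) and (F3) give
\[ \phi_\lambda(\det)\ge c(\lambda';m\rho,m\rho)=\sum_w\operatorname{sgn}(w)K_{\lambda',(m+1)(w\rho-\rho)}=K_{\lambda',0}. \]
The last equality holds because every weight $\mu$ of $V_{\lambda'}$ has $\spr(\mu)\le m$.

By Lemma \ref{lem:double}, we therefore have $\phi_\lambda(x_\sigma)\le(2q)^{\binom n2}\phi_\lambda(\Theta)$, except possibly in Case 3 with $t<t_0$. Up to translation, that leaves only finitely many shapes and finitely many $\lambda$ for each. We can enlarge the constant to cover those among them with $\phi_\lambda(\Theta)\ne0$. This proves (1).

For (2), let $\lambda$ be $\mu(\sigma)$ in decreasing order, so that $\phi_\lambda(x_\sigma)=1$. We have $S_1(\lambda)<S_1(\mu(\tau))$ and $S_{n-1}(\lambda)<S_{n-1}(\mu(\tau'))$, so $\phi_\lambda$ vanishes on $x_\tau$ and $x_{\tau'}$. Suppose that $\phi_\lambda(\det)>0$. Since $c(\lambda;\kappa,\kappa')>0$ always implies $\lambda_1\le\kappa'_1-\kappa_n$, fact (F2) gives
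\[ (n-11k)t-kt/100\le\bar\lambda_1\le(n-1)t+kt/100-(n-1). \]
Hence $n-1\le12kt\le24Lk$, a contradiction.
\end{proof}

\section{Linear Sections of the Schur Nonnegative Cone}

We now prove the main theorem. In outline, we construct immanants $W$ and $W'$ such that $W\preceq W'$ outside a narrow family of shapes, while on that family $W$ can be isolated from $W'$. On this family, two copies of Proposition \ref{prop:three} bound one discrete quantity $\eta$ from above and from below. This produces immanants whose coefficients are $1$, $\eta$ and $\eta^2$, up to a controlled error. Products of these encode polynomial inequalities over the integers.

\subsection{Admissible shapes}
Let $n=100Lk$ as in Section \ref{sec:det}; we will choose $L$ first and $k$ afterward. The core of our matrix consists of points arranged in nine groups,
\[ P_0,\quad U,\quad X_1,\quad X_2,\quad P_1,\quad X'_2,\quad X'_1,\quad U',\quad P_2, \]
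in this order. Each $P_i$ is a single point, $U$ and $U'$ have $n$ points each, and the other four groups have three points each. \textbf{Block 0} consists of the core rows of $U$ and the core columns of $U'$. For $i=1,2$, \textbf{block $i$} consists of the core rows of $X_i$ and the core columns of $X'_i$. We write $r_i,d_i,E_i,H_i$ for the data of Proposition \ref{prop:three} in block $i$.

We use two families of tests, split as in Section \ref{sec:split}. The \textbf{local tests} are $\caT(-e_i,3)$ and $\caT(e_i-2e_j,3)$, for all $i\ne j$, on each ruler formed by four consecutive points of $U$ or of $U'$. In every cluster, we place their auxiliary rows and columns nearest to the core. Their losses, and the number of their auxiliary rows or columns between two consecutive core points, are then bounded by an absolute constant. Fix $L$ larger than this constant plus $2$.

Put $p=2\cdot10^5L^2$, and assume $n>p$. In each of $U$ and $U'$, call the points numbered $1+\lfloor j(n-1)/p\rfloor$, for $0\le j\le p$, the \textbf{checkpoints}. The \textbf{global ruler} consists of the checkpoints and all points outside $U\cup U'$. It has $2p$ \textbf{long cells} between checkpoints, two cells in each group of three points, and eight \textbf{spacers} between groups. Let $z$ be the value of $m_j$ on the first long cell, and let $y$ be its value on the first cell of $X_2$. Consider the following conditions.
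\begin{enumerate}[(a)]
\item $p\,|m_j-z|<z$ on every long cell.
\item $|m_j-2z|<z$ on the first cells of $X_1$ and $X'_1$, and $|m_j-y|<z$ on the first cell of $X'_2$.
\item $|m_j-y-10z|<z$ on the second cells of $X_1,X_2,X'_2,X'_1$.
\item $0<m_j<2m_{j'}$ for every cell $j$ and every spacer $j'$.
\end{enumerate}
These amount to finitely many inequalities $\sum v_jm_j<0$ with $v$ integral. In each of them, the sum of $v_j$ over the spacers is at most $0$. The \textbf{global tests} are the corresponding $\caT(v,R)$, where $R$ is a fixed integer that is at least $2p$ and at least every $8\|v\|_1$. By (d), they include all the $\caT(-e_j,R)$. Let $Q$ be their total number of auxiliary rows and columns. Both $Q$ and the losses of the global tests are bounded independently of $k$.

Put $t=pz/(n-1)$. A shape is \textbf{admissible} if it passes all the split tests, $t<t_0$, and its block $0$ is exceptional. By Lemma \ref{lem:split}, the tightening of an admissible shape is admissible.

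\begin{lemma}\label{lem:adm}
If a shape passes all the split tests, then block $0$ is $t$-regular, $d_1$ and $d_2$ are positive, and
\[ r_1,\ d_2,\ |d_1-r_2|,\ |r_2-y|<13z. \]
If $k$ is large enough, there are admissible shapes with $r_2$ arbitrarily large.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:split}, the core passes the original tests. By Lemma \ref{lem:ruler}, conditions (a)--(d) hold, and $|g_j-g'_j|<z/p$ on every cell of the global ruler that is not a spacer.

So both gaps of each long cell are within $2z/p$ of $z$. Number the rows of $U$ from $1$ to $n$, and let $i$ lie between checkpoints $j$ and $j+1$. Then $a_i-a_1\in[(j-2)z,(j+3)z]$ and $(i-1)t\in[(j-1)z,(j+1)z]$. These two numbers differ by at most $4z\le400Lkt/p\le\varepsilon kt$.

In particular, $a_{n-1}-a_2\ge(n-3)t/2$, so $a_i-a_{i-1}\ge t/2$ for some $2<i<n$. Now consider the cells between consecutive points of $U$, and apply Lemma \ref{lem:ruler} to the local tests. By part (3), the cell just found has $m\ge t/4$. By part (2), the values of $m$ on adjacent cells differ by a factor of less than $2$. Hence all gaps in $U$ are at least $2^{-n-2}t$. The same arguments apply to the columns of $U'$, so block $0$ is $t$-regular.

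By (b) and (c), the first gaps of block $1$ lie in $(z,4z)$ and those of block $2$ lie in $(y-z,y+2z)$. The second gaps of both blocks lie in $(y+9z,y+12z)$. The stated bounds follow.

For the last assertion, take a tight shape with $a=b$ on the core. Let the gap between two consecutive points of $U$ or $U'$ be $L+(Q-j)_+$, where $j$ is the number of gaps separating it from the nearest checkpoint. Give the cells in (b) and (c) the lengths $2z$, $y$ and $y+10z$ indicated there, with $y\ge z$ arbitrary. Give the spacers length $y+10z$. The long cells then have length $L(n-1)/p+O(1)$ as $k\to\infty$. So for large $k$ there is room for all auxiliary rows and columns, and $t\le2L<t_0$.

Every local test has $\Psi_{\mathrm{core}}(0)\le2-L$, and for large $k$ every global test has $\Psi_{\mathrm{core}}(0)\le-z/2$. In both cases this outweighs the loss, so all split tests are passed. Block $0$ is exceptional by Proposition \ref{prop:det}(2).
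\end{proof}

Fix such a $k$. On admissible shapes $z$ is now bounded, and hence so are $r_1$, $d_2$, $d_1-r_2$ and $r_2-y$. Attach to each admissible shape the positive rational numbers
\[ \xi=d_1/r_1,\qquad\eta=r_2/d_2. \]
Call a subset of $\Q$ \textbf{periodic} if it is a nonempty finite union of cosets of $\nu\Z$, for some positive integer $\nu$.

\begin{lemma}\label{lem:line}
There are rational numbers $\alpha>0$, $\beta$, $\delta_0>0$, $\eta_0$ and a periodic set $\Pi$ with the following properties, where $\xi'=(\xi-\beta)/\alpha$.
\begin{enumerate}
\item An admissible shape with $\eta\ge\eta_0$ has either $\xi'=\eta\in\Pi$ or $\xi'\ge\eta+\delta_0$.
\item Every element of $\Pi\cap[\eta_0,\infty)$ equals both $\xi'$ and $\eta$ for some admissible shape.
\end{enumerate}
\end{lemma}
\begin{proof}
Passing a test is a Boolean combination of linear inequalities in the positions, since only finitely many entries $u$ need be tried. In an admissible shape, the gaps of block $0$ range over a finite set. So the set of admissible shapes is definable in Presburger arithmetic. Hence, for each of the finitely many values of $(r_1,d_2,d_1-r_2)$, the possible values of $r_2$ form an eventually periodic set of positive integers \cite{GS}.

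For each such value, the pairs $(\eta,\xi)$ lie on a rational line of positive slope. By Lemma \ref{lem:adm}, at least one of these lines contains infinitely many pairs. Among the lines that do, let $\xi=\alpha\eta+\beta$ be the one that is lowest for large $\eta$. Then $\xi'\ge\eta$ for all pairs with $\eta$ large, and the large values of $\eta$ at which equality occurs are those of a periodic set. Finally, $\delta_0$ exists because $\xi'$ and $\eta$ have bounded denominators.
\end{proof}

We enlarge the matrix once more, by inserting $N$ extra rows and $N$ extra columns between the clusters of the first two points of $X_2$. Call a shape admissible if it is admissible after these are deleted. The extra rows and columns force $y>N$, so we may fix $N$ such that every admissible shape has $\eta\ge\eta_0$. Conversely, when $\eta$ is large, a tight admissible shape of the previous matrix has room for them. So Lemma \ref{lem:line}(2) remains true for all large elements of $\Pi$.

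Let $D$ be the monomial that uses each remaining row and column once, as follows. It matches the extra rows with the extra columns, and the core row of each $P_i$ with its core column. It matches the core rows of $U',X'_1,X'_2$ with the core columns of $U,X_1,X_2$, respectively. List the split tests as $(A_j,B_j)$ for $j\ge1$, and put $A_0=x_\sigma$ and $B_0=C_0\Theta$ in block $0$. Define
\[ W=D\prod_{j\ge0}A_j,\qquad W'=D\sum_{j\ge0}B_j\prod_{i\ne j}A_i. \]
These are Schur nonnegative immanants of the complement of blocks $1$ and $2$.

\begin{lemma}\label{lem:select}
At a shape that is not admissible, $W\preceq W'$.

Conversely, take an admissible shape with $\eta$ sufficiently large, and let $\phi_1,\phi_2$ be nonzero coefficients of its blocks $1$ and $2$. Then there are a constant $c>0$ and a coefficient $\phi$, at some shape, such that
\[ \phi(Wf_1f_2)=c\,\phi_1(f_1)\phi_2(f_2),\qquad\phi(W'f_1f_2)=0 \]
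for all immanants $f_1,f_2$ of blocks $1$ and $2$.
\end{lemma}
\begin{proof}
If the $j$th split test fails, then $A_j\preceq B_j$. If all are passed but the shape is not admissible, then $A_0\preceq B_0$ by Lemma \ref{lem:adm} and Proposition \ref{prop:det}(1). In either case Lemma \ref{lem:product}(1) gives $W\preceq W'$.

For the converse, we may assume that the shape is tight. We first show that it remains admissible when an integer $\Omega>0$ is added to both gaps of every spacer. This does not affect the local tests or the gaps of the three blocks.

Consider a global test $\caT(v,R)$, and choose $u$ with $\Psi_{\mathrm{tight}}(u)<0$. Then $\Psi_{\mathrm{core}}(u)<0$. Put $m=\max m_j\ge y$. By \eqref{eq:psi}, some $\ell_{ii}(u)$ is positive and $o(u)<m/8$. By (d), each spacer has $m_j>m/2$. Lemma \ref{lem:ruler}(1) now shows that $\ell_{jj}(u)>3y/8$ for every spacer $j\ne i$. Applying it again, starting from one of these spacers, gives the same bound for all spacers.

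Fix a spacer $j$. Since $y$ is large and the clusters are tight, there is a real number exceeding all the values $a$ and $b-u$ of rows and columns before this spacer, and less than all those after it. When the spacer is lengthened by $\Omega$, the term $(b-a-u)_+$ of a factor increases by $\Omega$ if its row is before the spacer and its column is after it. Otherwise the term is unchanged. Thus $\Psi_{\mathrm{tight}}(u)$ and $\Psi_{\mathrm{core}}(u)$ change by the same amount, which is $v_j\Omega$ by \eqref{eq:psi}. The sum of these changes over the spacers is at most $0$, so the test is still passed.

Now let $\Omega\to\infty$. Every entry of blocks $0$, $1$ and $2$ is $6\Omega+O(1)$, $4\Omega+O(1)$ and $2\Omega+O(1)$, respectively. Every factor of $D$, or of $A_j$ or $B_j$ with $j\ge1$, has entry $i\Omega+O(1)$ for an integer $i$ with $i\le1$ or $i=8$. Let $\phi_0$ be a coefficient of block $0$ with $\phi_0(A_0)>0$ and $\phi_0(B_0)=0$. Let $\lambda^0,\lambda^1,\lambda^2$ be the weights that define $\phi_0,\phi_1,\phi_2$ at the lengthened shape. Their parts are also $6\Omega+O(1)$, $4\Omega+O(1)$ and $2\Omega+O(1)$.

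Let $\lambda$ consist of these parts together with the entries of $D\prod_{j\ge1}A_j$, in decreasing order. Regard each factor of that monomial as a block of size one. For large $\Omega$, Lemma \ref{lem:product}(2) applies. It gives the first formula for $\phi=\phi_\lambda$, with $c=\phi_0(A_0)$, and it shows that $\phi$ vanishes on the term $j=0$ of $W'f_1f_2$.

For $j\ge1$, choose an entry $u$ of $A_j$ or $B_j$ at which the function $\Psi$ of this test is negative. Let $\mu$ be the vector of entries of a monomial in the $j$th term of $W'f_1f_2$. For $i=0,1,2$, the parts of $\lambda^i$ and the coordinates of $\mu$ from block $i$ all lie on the same side of $u$, and they agree in number and in sum. Therefore
\[ \sum_l(\lambda_l-u)_+-\sum_l(\mu_l-u)_+=\Psi(u)<0, \]
and $K_{\lambda,\mu}=0$ by \eqref{eq:major} and (F1).
\end{proof}

\subsection{Encoding polynomial inequalities}
Let $\Gamma\subset\R^3$ be the convex cone generated by the vectors $(1,\eta,\eta^2)$ with $\eta\in\Pi$.

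\begin{prop}\label{prop:parabola}
There are rational immanants $Y_0,Y_1,Y_2,Z$ of the same size with the following properties.
\begin{enumerate}
\item For every coefficient $\phi$ at every shape, there is $(\gamma_0,\gamma_1,\gamma_2)\in\Gamma$ such that $|\phi(Y_i)-\gamma_i|\le\phi(Z)$ for $i=0,1,2$.
\item For every sufficiently large $\eta\in\Pi$, there are a coefficient $\phi$ and a constant $c>0$ such that $\phi(Z)=0$ and $\phi(Y_i)=c\eta^i$ for $i=0,1,2$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $E'_1=(E_1-\beta H_1)/\alpha$ and
\[ T_0=H_1E_2,\quad T_1=H_1H_2,\quad T_2=E'_1H_2,\quad\Delta=E'_1E_2-H_1H_2. \]
Let $M$ be the product of the monomials $x_{\mathrm{id}}$ of blocks $1$ and $2$. For positive integers $C_1,C_2$ to be chosen, set
\[ Y_i=WT_i,\qquad Z=C_1W\Delta+C_2W'M. \]
Property (1) is preserved under nonnegative combinations of functionals. By Lemma \ref{lem:product}(1), we need only check it for products of coefficients $\phi_1$ and $\phi_2$ of blocks $1$ and $2$ with a coefficient of the complementary block. Write $\phi_{12}$ for the product of $\phi_1$ and $\phi_2$.

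Suppose first that the shape is admissible, and put
\[ \mathbf v=(\phi_1(H_1),\phi_1(E'_1)),\qquad\mathbf v'=(\phi_2(E_2),\phi_2(H_2)). \]
If either vector is zero, we take $\gamma=0$. Otherwise, by Proposition \ref{prop:three} and Lemma \ref{lem:line}(1), their polar angles $\omega$ and $\omega'$ satisfy
\[ 0\le\omega'\le\arctan\eta\le\arctan\xi'\le\omega\le\pi/2. \]
The values of $\phi_{12}$ on $T_0,T_1,T_2,\Delta$ are $\|\mathbf v\|\|\mathbf v'\|$ times
\[ \cos\omega\cos\omega',\quad\cos\omega\sin\omega',\quad\sin\omega\sin\omega',\quad\sin(\omega-\omega'). \]
If $\xi'=\eta$, put $\eta^*=\eta\in\Pi$. Otherwise $\xi'\ge\eta+\delta_0$, and we choose $\eta^*\in\Pi\cap[\eta,\eta+\nu]$, where $\nu$ is a period of $\Pi$. By concavity of the arctangent, $\arctan\eta^*$ is in both cases within $(1+\nu/\delta_0)(\omega-\omega')$ of each of $\omega$ and $\omega'$. So there is $C_1$, depending only on $\nu$ and $\delta_0$, such that
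\[ \left|\phi_{12}(T_i)-\|\mathbf v\|\|\mathbf v'\|\frac{(\eta^*)^i}{1+(\eta^*)^2}\right|\le C_1\phi_{12}(\Delta). \]
Since $W$, $W'$ and $M$ are Schur nonnegative, this proves (1) at admissible shapes.

At any shape, (F1) bounds $|\phi_{12}(T_i)|$ and $|\phi_{12}(\Delta)|$ by $C_3\phi_{12}(M)$, for a constant $C_3$. Take $C_2\ge(C_1+1)C_3$. If the shape is not admissible, then $W\preceq W'$, so (1) holds with $\gamma=0$.

For (2), take an admissible shape with $\xi'=\eta$. Proposition \ref{prop:three} provides $\phi_1$ and $\phi_2$ with $\mathbf v=r_1(1,\eta)$ and $\mathbf v'=d_2(1,\eta)$. Then $\phi_{12}(\Delta)=0$ and $\phi_{12}(T_i)=r_1d_2\eta^i$. Now apply Lemma \ref{lem:select}.
\end{proof}

Let $\mathcal P_s$ be the space of real polynomials in $s$ variables that have degree at most $2$ in each variable. Let $\|P\|$ be the sum of the absolute values of the coefficients of $P$.

\begin{prop}\label{prop:poly}
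For each $s$ there are an integer $n$, a rational linear map $P\mapsto F_P$ from $\mathcal P_s$ to the $n\times n$ immanants, and a rational $n\times n$ immanant $G$ with the following properties.
\begin{enumerate}
\item If $P\ge0$ on $\Z^s$ and $c\ge\|P\|$, then $F_P+cG\in\caS_n$.
\item If $F_P+cG\in\caS_n$ for some $c\in\R$, then $P\ge0$ on $\Z^s$.
\end{enumerate}
\end{prop}
\begin{proof}
We first prove a variant, in which $\Z^s$ is replaced by $\Pi^s$ in (1), and by the points of $\Pi^s$ with all coordinates sufficiently large in (2).

By (F1), some integer multiple $M$ of $x_{\mathrm{id}}$ satisfies $\phi(M)\ge|\phi(Y_i)|+\phi(Z)$ for all $\phi$ and $i$. Take $s$ diagonal blocks, each carrying a copy of these immanants, and indicate the block by a superscript. For $P=\sum P_{i_1\dots i_s}\eta_1^{i_1}\cdots\eta_s^{i_s}$, put
\[ F_P=\sum P_{i_1\dots i_s}Y^{(1)}_{i_1}\cdots Y^{(s)}_{i_s},\qquad G=\sum_jZ^{(j)}\prod_{l\ne j}M^{(l)}. \]
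Let $\phi$ be a product of coefficients of the blocks, and let $\gamma^{(1)},\dots,\gamma^{(s)}\in\Gamma$ be given by Proposition \ref{prop:parabola}(1). Replacing one factor at a time, we find that
\[ \Big|\phi(F_P)-\sum P_{i_1\dots i_s}\gamma^{(1)}_{i_1}\cdots\gamma^{(s)}_{i_s}\Big|\le\|P\|\,\phi(G). \]
The sum on the left is a nonnegative combination of values of $P$ on $\Pi^s$. So (1) follows from Lemma \ref{lem:product}(1).

For (2), let $\eta_1,\dots,\eta_s\in\Pi$ be large, and choose a shape and a coefficient for each block by Proposition \ref{prop:parabola}(2). Translate the row positions so that they increase from block to block. Then translate the column positions by rapidly increasing amounts. This gives a shape of the whole matrix to which Lemma \ref{lem:product}(2) applies. The resulting coefficient of $F_P+cG$ is a positive multiple of $P(\eta_1,\dots,\eta_s)$. This proves the variant.

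The differences of elements of $\Pi$ generate a subgroup $g\Z$ of $\Q$, in which $\nu\Z$ has finite index. Hence, for some $l$, the linear form
\[ g^{-1}\big((\eta_1-\eta_2)+\dots+(\eta_{2l-1}-\eta_{2l})\big) \]
maps $\Pi^{2l}$ onto $\Z$. By periodicity, every integer is attained with all the $\eta_i$ as large as we please. Substitute such a form, in its own set of variables, for each variable of $P$. This is a rational linear map $\mathcal P_s\to\mathcal P_{2ls}$. The proposition follows by applying the variant to the image of $P$ and multiplying $G$ by a rational upper bound for the norm of this map.
\end{proof}

\subsection{The main theorem and its proof}
A subset of $\R^d$ is a \textbf{rational section} of $\caS_n$ if it is the inverse image of $\caS_n$ under an injective linear map defined over $\Q$. A convex cone is \textbf{pointed} if it contains no line.

\begin{theorem}\label{thm:main}
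A set $\caC\subseteq\R^d$ is a rational section of $\caS_n$ for some $n$ if and only if it is a pointed cone of the form
\[ \caC=\{c\in\R^d:\langle c,y\rangle\ge0\text{ for all }y\in S\}, \]
where $S\subseteq\Z^d$ is recursively enumerable. In that case, $\caC$ is a rational section of $\caS_n$ for all sufficiently large $n$.
\end{theorem}
\begin{proof}
The cone $\caS_n$ is defined by the inequalities $\phi\ge0$, which have integer coefficients and can be listed by an algorithm. At the shape $a_i=i$, $b_j=n(j+1)$, the entries of the Jacobi--Trudi matrix are algebraically independent, so $\caS_n$ is pointed. Both properties pass to rational sections. By Lemma \ref{lem:product}, we have $f\in\caS_n$ if and only if $f\,x_{n+1,n+1}\in\caS_{n+1}$, which gives the last assertion.

Conversely, let $\caC$ and $S$ be as in the statement. By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Mat}, $S$ is the projection to the first $d$ coordinates of the set of integer solutions $z$ of a system of polynomial equations over $\Z$. After adding variables, we may assume that each equation has one of the forms
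\[ z_i=1,\qquad z_i=z_j,\qquad z_i+z_j=z_l,\qquad z_iz_j=z_l, \]
with distinct indices. Let $\Sigma(z)$ be the sum, over all the equations, of the square of the difference of the two sides. It has degree at most $2$ in each variable.

Since $\caC$ is closed and pointed, there is a rational linear form $\psi$ with $\psi(c)\ge\|c\|_1$ on $\caC$. Introduce new variables $y_1,\dots,y_d$, put $z'=(z_1,\dots,z_d)$, and define
\[ P_c(y,z)=\langle c,y\rangle+\psi(c)\Big(\|y-z'\|_2^2+\big(1+\|y\|_2^2\big)\Sigma(z)\Big). \]
This polynomial has degree at most $2$ in each variable and depends linearly on $c$. Choose a positive integer $C$ with $\|P_c\|\le C\|c\|_1$ for all $c$. In the notation of Proposition \ref{prop:poly}, put
\[ \Lambda(c)=F_{P_c}+C\psi(c)\,G. \]

Let $c\in\caC$, and let $(y,z)$ be an integer point. If $\Sigma(z)\ge1$, then
\[ P_c(y,z)\ge\|c\|_1\big(1+\|y\|_2^2-\|y\|_\infty\big)\ge0. \]
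If $\Sigma(z)=0$, then $z'\in S$, and
\[ P_c(y,z)\ge\langle c,z'\rangle+\|c\|_1\big(\|y-z'\|_2^2-\|y-z'\|_\infty\big)\ge0. \]
Hence $\Lambda(c)\in\caS_n$ by Proposition \ref{prop:poly}(1).

Now let $c\in\R^d$ satisfy $\Lambda(c)\in\caS_n$. Given $y\in S$, choose a solution $z$ with $z'=y$. Then $\langle c,y\rangle=P_c(y,z)\ge0$ by Proposition \ref{prop:poly}(2), so $c\in\caC$. Thus $\caC=\Lambda^{-1}(\caS_n)$. The kernel of $\Lambda$ is contained in the pointed cone $\caC$, so $\Lambda$ is injective.
\end{proof}

\begin{corollary}\label{cor:main}
The following hold for every sufficiently large $n$.
\begin{enumerate}
\item There are $n\times n$ immanants $f_0,f_1,f_2$ with integer coefficients such that no algorithm decides, given $m\in\Z$, whether $f_0+mf_1+m^2f_2$ is Schur nonnegative.
\item The cone $\caS_n$ is not semialgebraic. In particular, it is not finitely generated.
\item There are $n\times n$ immanants $f,g$ with integer coefficients and a noncomputable real number $\theta$ such that $cf-g$ is Schur nonnegative if and only if $c\ge\theta$.
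\end{enumerate}
\end{corollary}
\begin{proof}
For an infinite recursively enumerable set $A\subseteq\Z$, let $\caC_A$ be the cone of polynomials of degree at most $2$ in one variable $X$ that are nonnegative on $A$. It is pointed, so Theorem \ref{thm:main} applies to it. After scaling, we may assume that the map defining the section is integral.

For (1), let $A$ be nonrecursive. For an integer $m$, the polynomial $2(X-m)^2-1$ lies in $\caC_A$ if and only if $m\notin A$.

For (2), the set of real $m$ with $4(X-m)^2-1\in\caC_\Z$ is $\Z+\frac12$, which is not semialgebraic.

For (3), take a computable increasing sequence of rationals $\theta_i$ with a noncomputable finite limit $\theta$ \cite{Specker}. Apply the theorem to the cone in $\R^2$ defined by $c_2\ge0$ and $c_1\ge\theta_ic_2$ for all $i$.
\end{proof}

The proof of Lemma \ref{lem:select} isolates a single Schur coefficient, and it does not apply to coefficients in the monomial basis. So our argument leaves open the corresponding problem for the monomial nonnegative immanants of \cite{DGS2}, which are those whose values on Jacobi--Trudi matrices are nonnegative combinations of monomial symmetric functions.

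\begin{question}
Does Theorem \ref{thm:main} hold for the cones of monomial nonnegative immanants? What is the smallest $n$ for which $\caS_n$ is not finitely generated?
\end{question}

\end{document}
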